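\documentclass[12pt,letterpaper]{amsart}
\usepackage{amsfonts,amsmath,amssymb,hyperref,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\newcommand{\parag}[1]{\medskip\par\noindent{\bf #1} }
\def\R{\mathbb R}
\def\F{\mathbb F}
\def\E{\mathbb E}
\def\one{\mathbf 1}
\def\bin{\mathrm b}
\def\bal{\one_{\rm bal}}

\title{Sums and quotients in function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every finite set $A$ of nonzero Laurent series over $\F_q$ satisfies $|A+A|\,|A/A|\ge c(\varepsilon)|A|^{3-\varepsilon}/q$. The exponent $3$ and the factor $1/q$ are best possible. For fixed $q$, it follows that $A$ determines at least $|A|^{3/2-o(1)}$ sums or quotients. The inequality extends to every field of positive characteristic, with a sharp correction term for finite subfields. We also settle Ruzsa's problem on bi-Sidon sets, up to a factor $N^{o(1)}$, for sets of $N$ polynomials of degree $N^{o(1)}$ over a fixed field of odd order.
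\end{abstract}

\maketitle

\section{Introduction}

For a finite set $A$ of nonzero elements of a field, let $A+A$, $A-A$, $AA$, and $A/A$ denote the sets of its pairwise sums, differences, products, and quotients. Erd\H os and Szemer\'edi \cite{ES} conjectured that, for sets of integers, $\max\{|A+A|,|AA|\}\ge|A|^{2-o(1)}$. Over the reals, this was disproved by Bloom, Sawin, Schildkraut, and Zhelezov \cite{BSSZ}, and the true exponent is unknown. Solymosi \cite{Sol} showed that it is at least $4/3$, for quotients as well as for products. After a long series of refinements, the record for products is $1.338794$, due to Jia and Shen \cite{JS}.

\smallskip
The exponent $3/2$ is a natural next target, as a problem of Ruzsa illustrates. A set is \emph{bi-Sidon} if its pairwise sums are distinct and so are its pairwise products. Pach and Zakharov \cite{PZ} suggested that every set of $N$ reals should contain a bi-Sidon subset of size $N^{1/2+o(1)}$. Their argument would prove this, given an energy version of the sum-product estimate with exponent $3/2$.

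\smallskip
In this note, we reach the exponent $3/2$ for sums and quotients in function fields. The basic example is the field $\F_q((t))$ of Laurent series, which contains the polynomial ring $\F_q[t]$. Here, Bloom and Jones \cite{BJ} proved the sum-product exponent $6/5$. The usual incidence estimates in characteristic $p$ (see, e.g., \cite{RSS}) require $|A|$ to be small in terms of $p$, so they do not help when $q$ is fixed. Two examples show what one may hope for.
\begin{itemize}
\item If $A=\{t,t^2,\ldots,t^N\}$, then $|A/A|<2N$ and $|A\pm A|\le N^2$.
\item If $A$ consists of the $N=q^r-1$ nonzero polynomials of degree less than $r$, then $|A\pm A|\le N+1$ and $|A/A|\le N^2/(q-1)$.
\end{itemize}
Our main result matches them.

\begin{theorem}\label{main}
For every $\varepsilon>0$, there is $c>0$ such that, for every prime power $q$ and every finite set $A\subset\F_q((t))^\times$, we have
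\[
|A\pm A|\,|A/A|\ge c\,|A|^{3-\varepsilon}/q .
\]
\end{theorem}

Here and below, either sign may be chosen. Theorem~\ref{main} is a special case of a statement about arbitrary field extensions. Let $k\subset K$ be fields, with $k$ algebraically closed in $K$. For a finite nonempty $A\subset K$, put
\[
M(A)=\max_{x,y\in K}|A\cap(x+yk)| .
\]

\begin{theorem}\label{general}
For every $\varepsilon>0$, there is $c>0$, independent of $k$ and $K$, such that all finite nonempty sets $A,D\subset K^\times$ satisfy
\begin{enumerate}[(i)]
\item $|A\pm A|\,|A/A|\ge c\,|A|^{3-\varepsilon}/M(A)$;
\item $|A\pm A|\,|AA|^2\ge c\,|A|^{4-\varepsilon}/M(A)$;
\item $|D(A-a)|\ge c\,(|A||D|)^{1-\varepsilon}/M(A)$ for some $a\in A$.
\end{enumerate}
\end{theorem}

In any field $K$ of positive characteristic, we may take $k$ to be the union of the finite subfields. For $K=\F_q((t))$, this gives $k=\F_q$ and $M(A)\le q$, so Theorem~\ref{main} follows from (i). Part (iii) then gives the essentially optimal bound $|A(A-A)|\ge|A|^{2-o(1)}$ for fixed $q$.

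\smallskip
The closest earlier work is the weak pinned distance theorem of OpenAI \cite{OAI}, which concerns the real plane. From it, we borrow the idea of applying the product formula to nested balls at all valuations, together with an extremal choice of the configuration and a variance estimate. The underlying double counting goes back to Gallagher's larger sieve \cite{Gal}. Our main task is to deal with a completely arbitrary multiplier, such as a random element of $D$ in (iii). This freedom is what leads to (i).

\smallskip
We do not obtain an energy version of Theorem~\ref{main}, and Ruzsa's problem over $\R$ remains open. For polynomials of moderate degree, however, energies can be avoided altogether.

\begin{theorem}\label{bisidon}
Let $q$ be odd and $d\ge1$. Every set of $N$ polynomials of degree at most $d$ in $\F_q[t]$ has a bi-Sidon subset of size at least $c_q\sqrt{N/d}$, where $c_q>0$ depends only on $q$.
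\end{theorem}

For $d=N^{o(1)}$, this gives the exponent $1/2$ suggested in \cite{PZ}. By the second example above, it cannot be improved.

\section{Balls, entropy, proof idea}

All logarithms are natural, and all random variables have finite range. We write $H$ for entropy, $I$ for mutual information, $\bin(\cdot)$ for the binary entropy function, and $x_+=\max\{x,0\}$.

\parag{Balls.}
Only finitely many elements of $K$ will be involved, so we may assume that $K$ is finitely generated over $k$. Then $K$ is the function field of a normal projective variety over $k$. To each prime divisor, associate the valuation $v$ given by its degree times the order of vanishing along it. For $x\in K^\times$, only finitely many $v(x)$ are nonzero, and the \emph{product formula} states that $\sum_v v(x)=0$; see \cite[Section 1.4]{BG}. Moreover, if $v(x)=0$ for all $v$, then $x\in k$. We put $v(0)=\infty$.

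Fix a set $A\subset K$ of size $N\ge2$. For each $v$ and each $\ell\in\R$, the condition $v(x-y)>\ell$ defines an equivalence relation on $A$. For $B\subset A$ with $2\le|B|<N$, let $w_B$ be the sum, over all $v$, of the length of the set of $\ell$ for which $B$ is an equivalence class. We call $B$ a \emph{ball} if $w_B>0$. For distinct $x,y\in A$, the product formula gives
\begin{equation}\label{design}
\sum_{B\ni x,y}w_B=\sum_v\Big(v(x-y)-\min_{z,z'\in A}v(z-z')\Big)=h_0,
\end{equation}
where $h_0$ does not depend on $x$ and $y$. If there are no balls, then all nonzero differences in $A$ have the same valuations, and so $M(A)=|A|$.

Let $(X,X')$ be a uniformly random pair of distinct elements of $A$. We call $X'$ the \emph{pin}. For a ball $B$, put
\[
m_B=\frac{|B|-1}{N-1}=\Pr[X\in B\mid X'\in B].
\]
For any family of random variables $\Psi_B$ indexed by the balls, write
\[
\langle\Psi\rangle=\sum_Bw_B\,\E[\one_{X'\in B}\Psi_B]=\E\sum_v\int_\R\Psi_{B(v,\ell)}\,d\ell .
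\]
Here $B(v,\ell)=\{x\in A:v(x-X')>\ell\}$, and the integrand is taken to be $0$ if this set is $\{X'\}$ or $A$. Finally, let
\[
\mathcal E=\langle m\log(1/m)\rangle .
\]
The first lemma says that if $A$ is decomposed into large pieces, then a typical piece meets the balls in nearly the right proportions.

\begin{lemma}\label{equi}
Let $0<\Delta<1$, let $W$ be a random variable on the same probability space, and let $\mu$ be the conditional law of $X$ given $(X',W)$. If $\E[\max_x\mu(x)\mid X']\le\Delta$ for every value of $X'$, then
\[
\big\langle(\mu(B)-m_B)^2\big\rangle\le\frac{5\mathcal E}{\log(1/\Delta)} .
\]
\end{lemma}

\begin{proof}
Fix $X'=x'$, and let $\sigma(x)=\mu(x)-\frac1{N-1}$ for $x\ne x'$ and $\sigma(x')=0$. By \eqref{design}, for distinct $x,y\in A\setminus\{x'\}$, we have
\[
\sum_{B\ni x,x';\ y\notin B}w_B=\sum_{B\ni x,y;\ x'\notin B}w_B .
\]
Multiply by $\sigma(x)\sigma(y)$ and sum. Since $\sigma(A)=0$, we obtain
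\[
\sum_{B\ni x'}w_B\,\sigma(B)^2=\sum_{B\not\ni x'}w_B\Big(-\sum_{x\ne y\in B}\sigma(x)\sigma(y)\Big).
\]
Now average over $W$. As $\E\mu(x)=\frac1{N-1}$ and $\mu\ge0$, the expectation of the bracket is at most $|B|(|B|-1)/(N-1)^2$. The bracket is also at most $\sum_x\sigma(x)^2\le\max_x\mu(x)$, so its expectation is at most $\Delta$. Averaging over $x'$ gives
\[
\big\langle(\mu(B)-m_B)^2\big\rangle\le\sum_Bw_B(1-m_B)\min\Big\{\frac{|B|}Nm_B,\ \Delta\Big\}.
\]
Compare this, term by term, with $\mathcal E=\sum_Bw_B\frac{|B|}Nm_B\log(1/m_B)$. If $m_B\le\Delta^{1/4}$, the ratio is at most $4/\log(1/\Delta)$. Otherwise, since $|B|/N\ge m_B$ and $\log(1/m_B)\ge1-m_B$, it is at most $\Delta^{1/2}\le1/\log(1/\Delta)$.
\end{proof}

\parag{Two facts about entropy.}
The next lemma shows that if $u+\eta$ says little about the size of $u$, then the tails of $u$ must be lighter than those of $\eta$.

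\begin{lemma}\label{tails}
For every $\kappa\in(0,\frac12]$, there are $\gamma>0$ and $C_1\ge1$ with the following property. Let $u,\eta$ be independent real random variables such that
\begin{equation}\label{hyp}
H(\one_{u>t}\mid u+\eta)\ge\kappa H(\one_{u>t})\qquad\text{for all }t\in\R .
\end{equation}
Then, writing $m(\ell)=\Pr[\eta>\ell]$, we have
\[
\int_\R\bin(\Pr[u>t])\,dt\le C_1\int_\R\big(m(\ell)(1-m(\ell))\big)^{1+\gamma}d\ell .
\]
\end{lemma}

\begin{proof}
Translate $u$ and $\eta$ so that $0$ is a median of both. Put $\beta(t)=\Pr[u>t]$ and $m_*(s)=\Pr[|\eta|>s]$, and let
\[
\lambda=1-\frac\kappa4,\qquad1+\gamma=\frac\lambda{1-\kappa/2},\qquad J=\int_0^\infty m_*(s)^{1+\gamma}ds .
\]
Since $0$ is a median of $\eta$, $J$ is at most a constant times the integral on the right-hand side of the lemma. Also, $\bin(\beta)=O_\kappa(\beta^\lambda)$, and \eqref{hyp} holds for $(-u,-\eta)$ as well. So it is enough to prove that $\int_0^\infty\beta^\lambda=O_\kappa(J)$.

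Let $C_0=2e^4$. Choose $\beta_0\in(0,\frac12)$ with $C_0\beta_0^{1+\gamma-\lambda}\le\frac14$, and then $\alpha\in(0,\frac\kappa2]$ with $\bin(2\alpha)\le\kappa\bin(\beta_0)$. Let $s\ge0$ be minimal with $m_*(s)\le\alpha$, and put $T=4s/\alpha$. As $s\alpha^{1+\gamma}\le J$, we have $T=O_\kappa(J)$.

First, we claim that $\beta(T/2)<\beta_0$. The indicators $\one_{u>t}$ and $\one_{u+\eta>t}$ differ with probability at most $\alpha+\beta(t-s)-\beta(t+s)$. Hence, by \eqref{hyp} and Fano's inequality, if $t\ge0$ and $\beta(t)\ge\beta_0$, then $\beta(t-s)-\beta(t+s)\ge\alpha$. For $s=0$, this proves the claim. If $s>0$ and the claim fails, we can apply this to each of $t=s,3s,5s,\ldots$ up to $T/2$. There are more than $1/(2\alpha)$ such values, contradicting $\beta(0)\le\frac12$.

Next, let $t>T$ with $\beta=\beta(t)>0$, and put $\rho=m_*(t/4)+\beta(t/2)\ge\beta$. The event $F=\{u+\eta>3t/4\}$ has probability at most $\rho$. By independence, the probability that $u>t$ and $F$ fails is at most $\alpha\beta$. We have $z\bin(x/z)\le x\log(ez/x)$ for $0<x\le z$, and the right-hand side increases in both variables. Therefore,
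\[
\kappa\beta\log\frac1\beta\le H(\one_{u>t}\mid\one_F)\le\beta\log\frac{e\rho}\beta+\alpha\beta\log\frac e{\alpha\beta}.
\]
Since $\alpha\le\kappa/2$ and $\alpha\log(e/\alpha)\le1$, it follows that $\beta^{1-\kappa/2}\le e^2\rho$. Raising this to the power $1+\gamma\le2$ and using the claim, we get
\[
\beta(t)^\lambda\le C_0m_*(t/4)^{1+\gamma}+\tfrac14\beta(t/2)^\lambda\qquad(t>T).
\]
Thus, the finite integral $L=\int_T^\infty\beta^\lambda$ satisfies $L\le4C_0J+\frac12(L+\frac T2)$. Consequently, $\int_0^\infty\beta^\lambda\le T+L=O_\kappa(J)$.
\end{proof}

If $a,U,U'$ are independent elements of an abelian group, then
\begin{equation}\label{dp}
I(a;UU'a)\le I(a;Ua)=H(Ua)-H(U).
\end{equation}
This is the Kaimanovich--Vershik inequality \cite{KV}. We use it to construct a multiplier that hides almost everything about a pair $(a,b)$, apart from its ratio.

\begin{lemma}\label{noise}
Let $a,b$ be independent random elements of $K^\times$, let $T=a/b$, and let $r$ be a positive integer. There is a random $U\in K^\times$, independent of $(a,b)$, such that
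\[
H(U)\le4^rH(T)\qquad\text{and}\qquad I(a;Ua\mid T)\le H(T)/r .
\]
\end{lemma}

\begin{proof}
Let $U_j$ be a product of $j$ fresh independent copies of $T$. By \eqref{dp}, the numbers $d_j=H(U_{j+1})-H(U_j)=I(T;U_jT)$ are nonnegative and nonincreasing, and $d_0=H(T)$. For $j\ge1$, let $U,U'$ be independent copies of $U_j$. Again by \eqref{dp},
\[
I(a;Ua)+I(b;U'/b)\le I(a;U_{j-1}a)+I(b;U_{j-1}a/b)=d_{j-1}.
\]
The pair $(Ua,U'/b)$ determines $UU'T$. Hence,
\begin{align*}
I(a;Ua\mid T)&\le I(a,b;\,Ua,U'/b\mid T)\\
&=I(a;Ua)+I(b;U'/b)-I(T;\,Ua,U'/b)\le d_{j-1}-d_{2j}.
\end{align*}
As $2j\le4j-1$, these upper bounds for $j=1,4,\ldots,4^{r-1}$ add up to at most $d_0$. One of these values of $j$ works.
\end{proof}

\parag{Proof idea.}
Theorem~\ref{general} will follow from the next statement: once the pin is known, a random difference can be almost recovered from its product with \emph{any} independent multiplier.

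\begin{prop}\label{key}
For every $\kappa\in(0,\frac12]$, there is a constant $C(\kappa)$ with the following property. Let $A\subset K$ be finite, $|A|\ge2$, and let $(X,X')$ be a uniformly random pair of distinct elements of $A$. Let $U\in K^\times$ be independent of $(X,X')$, and let $\nu$ be the conditional law of $X$ given $X'$ and $Y=U(X-X')$. Then
\[
\E\Big(\log\frac1{\nu(X)}-\log M(A)\Big)_+\le\kappa\big(H(U)+\log|A|\big)+C(\kappa).
\]
\end{prop}

To prove this, we take a worst counterexample. It cannot be made worse by conditioning $U$ or by passing to a ball. Together with Lemma~\ref{tails}, this forces a positive proportion of $\mathcal E$ to come from balls with $m_B$ bounded away from $0$ and $1$. On such balls, Lemma~\ref{equi} is effective. It shows that, on the event that $\nu(X)$ is small, $v(X-X')$ is nearly independent of $v(U)$, and also nearly independent of $v(Y)$. This is incompatible with the equation $v(Y)=v(U)+v(X-X')$.

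\section{Proof of Proposition \ref{key}}

Write $M=M(A)$. All constants in this section depend only on $\kappa$. We will choose a large constant $\tau$ at the end, and take $C(\kappa)=\tau+2$.

It is convenient to let the multiplier depend on the pin. A \emph{configuration} consists of a subset $A'\subset A$ with $|A'|\ge2$ and, for each $x'\in A'$, a probability distribution on the range of the original $U$. Given a configuration, choose a uniformly random pair $(X,X')$ of distinct elements of $A'$, and then draw $U$ from the distribution attached to $X'$. Define $Y$ and $\nu$ as before, and put
\[
\Phi=\E\Big(\log\frac1{M\nu(X)}\Big)_+-\kappa H(U\mid X')-\kappa\log(|A'|-1).
\]
By compactness, some configuration maximizes $\Phi$. Suppose, for contradiction, that the maximum exceeds $\tau+2$. From now on, we work with this configuration, rename $A'$ as $A$, and use the notation of Section 2. We still have $M(A)\le M$.

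Let $G$ be the event that $\nu(X)\le e^{-\tau}$. Since $\nu$ is supported on $N-1$ points, we have $\Pr[(N-1)\nu(X)<e^{-t}]\le e^{-t}$ for $t\ge0$. Therefore,
\[
\tau+2+\kappa\log(N-1)<\E\log\frac1{\nu(X)}\le\tau+\Pr[G]\log(N-1)+1 .
\]
It follows that
\begin{equation}\label{good}
\Pr[G]\ge\kappa\qquad\text{and}\qquad N-1>e^\tau ,
\end{equation}
where the second inequality uses $\E\log(1/\nu(X))\le\log(N-1)$. The same tail bound gives $\Phi\le1$ if $N\le M$. Hence $N>M$, so $A$ has at least one ball, and $\mathcal E>0$.

\parag{Step 1: Conditioning the multiplier.}
Fix the pin, and let $F$ be an event determined by $U$. If we condition $U$ on the observed value of $\one_F$, then $\nu(X)$ is divided by the conditional probability of this value given $Y$. On average, the first term of $\Phi$ for this pin decreases by at most $H(\one_F\mid Y)$, while $H(U)$ decreases by exactly $H(\one_F)$. By maximality,
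\[
H(\one_F\mid Y)\ge\kappa H(\one_F).
\]
Thus, for every pin and every valuation $v$, the independent variables
\[
u=v(U),\qquad\eta=v(X-X')
\]
satisfy \eqref{hyp}, because $u+\eta=v(Y)$. Note that $\Pr[\eta>\ell]=m_{B(v,\ell)}$ whenever $B(v,\ell)$ is a ball, and that this probability is $0$ or $1$ otherwise.

We draw two conclusions from Lemma~\ref{tails}. Let $\psi(x)=x\log(1/x)$. Since $\nu(B(v,\ell))=\Pr[u<v(Y)-\ell\mid Y]$, a change of variables and Jensen's inequality give
\[
\E\int\psi\big(\nu(B(v,\ell))\big)\,d\ell=\int\E\,\psi(\Pr[u<t\mid Y])\,dt\le\int\bin(\Pr[u>t])\,dt .
\]
Also, if $u_0$ is a median of $u$, then $\E|u-u_0|=\int\min\{\Pr[u>t],\Pr[u\le t]\}\,dt$ is bounded by the same integral. Summing over $v$ and averaging over the pin, we obtain
\begin{equation}\label{loss}
\max\Big\{\big\langle\psi(\nu(B))\big\rangle,\ \E\sum_v|u-u_0|\Big\}\le C_1\big\langle(m(1-m))^{1+\gamma}\big\rangle .
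\end{equation}

\parag{Step 2: Passing to a ball.}
Let
\[
\Theta=\Big(\log\frac1{M\nu(X)}\Big)_+-\kappa H_{X'},
\]
where $H_{x'}$ is the entropy of the distribution attached to $x'$. Then $\Phi=\E\Theta-\kappa\log(N-1)$. Restricting the configuration to a ball $B$ amounts to conditioning on $X,X'\in B$, and it replaces $\nu(X)$ by $\nu(X)/\nu(B)$. By maximality,
\[
\E[\Theta-\E\Theta\mid X,X'\in B]+\kappa\log\frac1{m_B}\le\E\Big[\log\frac1{\nu(B)}\;\Big|\;X,X'\in B\Big].
\]
Multiply by $w_B\Pr[X,X'\in B]$ and sum over $B$. By \eqref{design}, the first terms add up to $h_0\E[\Theta-\E\Theta]=0$. Using \eqref{loss}, we get
\begin{equation}\label{ent}
\kappa\mathcal E\le\big\langle\psi(\nu(B))\big\rangle\le C_1\big\langle(m(1-m))^{1+\gamma}\big\rangle .
\end{equation}

Choose $\theta\in(0,\frac12)$ with $C_1\theta^\gamma\le\kappa/2$. Call a ball \emph{balanced} if $\theta\le m_B\le1-\theta$. Let $\bal$ be the indicator of this property, and put $h=\langle\bal\rangle$. As $m(1-m)\le\psi(m)$, the unbalanced balls contribute at most $\kappa\mathcal E/2$ to the right-hand side of \eqref{ent}. The balanced ones contribute at most $C_1h$. Together with \eqref{loss}, this shows that, for a constant $C_2\ge1$,
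\begin{equation}\label{scale}
0<\mathcal E\le C_2h,\qquad\E\sum_v|u-u_0|\le C_2h .
\end{equation}

\parag{Step 3: Equidistribution.}
Put $p(x)=\Pr[G\mid X'=x]$. We apply Lemma~\ref{equi} to three random variables:
\begin{itemize}
\item $W_1$ equals $Y$ if $G$ holds, and a dummy symbol otherwise;
\item $W_2=(U,\one_G)$;
\item $W_3\in\{0,1\}$ is a fresh coin toss with mean $p(X)$.
\end{itemize}
For a fixed pin, $\E\max_x\mu(x)=\sum_z\max_x\Pr[X=x,W=z]$. In the case of $W_1$, a value $y$ of $Y$ contributes at most $e^{-\tau}\Pr[Y=y]$ to this sum, and the dummy symbol contributes at most $1/(N-1)$. For $W_2$ and $W_3$, the sum is at most $2/(N-1)$, since $X$ is uniform and independent of $U$. By \eqref{good}, we can take $\Delta=2e^{-\tau}$ in all three cases. The Cauchy--Schwarz inequality and \eqref{scale} now give
\begin{equation}\label{near}
\Big\langle\bal\,\big|\Pr[X\in B\mid X',W_i]-m_B\big|\Big\rangle\le\delta h\qquad(i=1,2,3),
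\end{equation}
where $\delta=\big(5C_2/(\tau-\log2)\big)^{1/2}$ tends to $0$ as $\tau\to\infty$.

We use $W_3$ to show that the balanced balls do not avoid the pins for which $G$ is likely. Put $P_B=\E[\one_{X'\in B}\,p(X')]$. For large $\tau$, \eqref{good} implies that $\E[p(X)\mid X']\ge\kappa/2$. Also, $\E[\one_{X\in B}\,p(X)\mid X']\le2P_B$. So, for a balanced $B$,
\[
\E[(m_B-\one_{X\in B})W_3\mid X']\ge\theta\kappa/2-2P_B .
\]
By \eqref{near}, it follows that $2\langle\bal P_B\rangle\ge(\theta\kappa/2-\delta)h$. If $\delta\le\theta\kappa/10$, then
\begin{equation}\label{pins}
\big\langle\bal\,p(X')\big\rangle=\sum_{B\text{ balanced}}w_BP_B\ge\langle\bal P_B\rangle\ge\theta\kappa h/5 .
\end{equation}

\parag{Step 4: The contradiction.}
Let $R=10C_2/(\theta\kappa)$. Fix the pin and a valuation $v$. The levels $\ell$ for which $B(v,\ell)$ is balanced form an interval $L_v$, of length $s_v$, say. If $s_v>0$, let $g(t)$ be $(t-u_0)/(2Rs_v)$ truncated to $[-1,1]$, and consider
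\[
\Gamma_v=\int_{L_v}\E\Big[\one_G\,\big(\one_{\eta>\ell}-m_{B(v,\ell)}\big)\big(g(u+\eta-\ell)-g(u)\big)\;\Big|\;X'\Big]\,d\ell .
\]
If $s_v=0$, put $\Gamma_v=0$. Given the pin, $\one_G\,g(u+\eta-\ell)=\one_G\,g(v(Y)-\ell)$ is a function of $W_1$, and $\one_G\,g(u)$ is a function of $W_2$. Both are bounded by $1$ in absolute value. Hence, \eqref{near} yields
\begin{equation}\label{upper}
\E\sum_v\Gamma_v\le2\delta h .
\end{equation}

On the other hand, $g$ is nondecreasing, so the product of the two brackets in $\Gamma_v$ is never negative. The first bracket has absolute value at least $\theta$. The second has absolute value at least $1/(8R)$, provided that $|u-u_0|\le Rs_v$ and $|\eta-\ell|\ge s_v/4$. For any value of $\eta$, the last condition holds on at least half of $L_v$. By Markov's inequality,
\[
\Gamma_v\ge\frac\theta{16R}\Big(s_v\,p(X')-\frac1R\,\E\big[|u-u_0|\;\big|\;X'\big]\Big).
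\]
Sum over $v$ and average over the pin. Since $\E\sum_vs_v\,p(X')=\langle\bal\,p(X')\rangle$, we obtain from \eqref{scale}, \eqref{pins}, and \eqref{upper} that
\[
2\delta h\ge\frac\theta{16R}\Big(\frac{\theta\kappa h}5-\frac{C_2h}R\Big)=\frac{\theta^2\kappa}{160R}\,h .
\]
Here $h>0$, and $\theta$ and $R$ do not depend on $\tau$. This is a contradiction if $\tau$ is large enough. \qed

\section{Proofs of Theorems \ref{general} and \ref{bisidon}}

\parag{Proof of Theorem~\ref{general}.}
We may assume that $N=|A|\ge2$. Write $M=M(A)$.

For (iii), let $U$ be uniform on $D$. By Proposition~\ref{key},
\begin{align*}
H(Y\mid X')&=H(X,U\mid X')-H(X\mid X',Y)\\
&\ge\log(N-1)+\log|D|-\log M-\kappa\log(N|D|)-C(\kappa).
\end{align*}
As $Y\in D(A-X')$, it remains to take $\kappa\le\varepsilon$ and to choose the best value of $X'$.

For (i) and (ii), let $n=\lfloor N/2\rfloor$, and choose disjoint $n$-element sets $A_1\subset A$ and $A_2\subset\mp A$. Let $a\in A_1$ and $b\in A_2$ be uniform and independent, and put
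\[
Z=a-b\in A\pm A,\qquad T=a/b\in\mp A/A .
\]
Let $U\in K^\times$ be independent of $(a,b)$. We apply Proposition~\ref{key} to $A_1\cup A_2$, for which $M(A_1\cup A_2)\le2M$. The event $\{X\in A_1,\ X'\in A_2\}$ has probability at least $\frac14$, and conditioning on it does not decrease $\nu(X)$. Thus,
\[
H(a\mid b,UZ)\le\log(2M)+4\kappa\big(H(U)+\log N\big)+4C(\kappa).
\]

Since $T\ne1$, the pair $(Z,T)$ determines $(a,b)$. So we have $I(T;Z)=H(Z)+H(T)-2\log n$. Moreover, given $T$, the variables $UZ=Ua(1-1/T)$ and $Ua$ determine each other, as do $(a,b)$ and $a$. By the chain rule and data processing,
\begin{align*}
\log n-H(a\mid b,UZ)&\le I(a,b;UZ)=I(T;UZ)+I(a;Ua\mid T)\\
&\le H(Z)+H(T)-2\log n+I(a;Ua\mid T).
\end{align*}
Combining the last two displays, we get
\begin{equation}\label{final}
H(Z)+H(T)+I(a;Ua\mid T)\ge(3-4\kappa)\log N-\log M-4\kappa H(U)-O_\kappa(1).
\end{equation}

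To prove (i), take $U$ from Lemma~\ref{noise} with $r=\lceil4/\varepsilon\rceil$. As $H(T)\le2\log N$, we have $I(a;Ua\mid T)\le\frac\varepsilon2\log N$ and $H(U)\le2\cdot4^r\log N$. Choose $\kappa$ so that $4\kappa(1+2\cdot4^r)\le\varepsilon/2$. Since $H(Z)\le\log|A\pm A|$ and $H(T)\le\log|A/A|$, \eqref{final} gives (i).

To prove (ii), let $U$ be uniform on $A$. Then
\[
H(T)+I(a;Ua\mid T)=H(Ua,Ub)-H(U)\le2\log|AA|-\log N,
\]
and (ii) follows from \eqref{final} with $\kappa\le\varepsilon/8$. \qed

\parag{Proof of Theorem~\ref{bisidon}.}
Pach and Zakharov \cite{PZ} pull back a random parabola, which is an additive Sidon set. We pull back a random circle, which is almost Sidon for both operations.

Let $A$ be the given set, and let $Q=q^j$ be the smallest power of $q$ with $Q^2\ge4dN$. There are at least $Q^2/(4j)$ monic irreducible polynomials of degree $2j$, and at most $d/(2j)$ of them divide any given nonzero element of $A-A$. Modulo a random one, two given elements of $A$ collide with probability at most $2d/Q^2\le1/(2N)$. Hence, some ring homomorphism $\F_q[t]\to\F_{Q^2}$ maps $A$ onto a set $A^*$ of size at least $N/2$. It is enough to find a large bi-Sidon subset of $A^*$, and to take one preimage of each of its elements.

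Write $\bar z=z^Q$. For $o\in\F_{Q^2}^\times$, let $C_o=\{o+w:w\bar w=1\}$. Each point lies on at least $Q$ of these $Q^2-1$ circles, so we can fix $o$ with $|A^*\cap C_o|\ge N/(2Q)$. An unordered pair of points $z_i=o+w_i\in C_o$ is determined by $\sigma=w_1+w_2$ and $\pi=w_1w_2$. Since $\bar\sigma=\sigma/\pi$, the sum $z_1+z_2$ determines the pair, unless it equals $2o$. The product $P=z_1z_2$ satisfies
\[
o\sigma+\pi=P-o^2,\qquad-\bar o\sigma+(\bar P-\bar o^2)\pi=1 .
\]
The determinant of this linear system vanishes for exactly one value $P=P_0$. So, the product determines the pair, unless it equals $P_0$.

Delete from $A^*\cap C_o$ the at most three points with $z=0$ or $z^2=P_0$. Join two of the remaining points if their sum is $2o$ or their product is $P_0$. As $q$ is odd, this graph has no loops, and all its degrees are at most $2$. It has an independent set of size at least $N/(6Q)-1$, and this set is bi-Sidon. Since $Q\le2q\sqrt{dN}$ and a singleton is always bi-Sidon, the theorem follows. \qed

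\begin{thebibliography}{99}\footnotesize
\bibitem{BJ} T.~F.~Bloom and T.~G.~F.~Jones, A sum-product theorem in function fields, \emph{Int. Math. Res. Not.} (2014), 5249--5263.
\bibitem{BSSZ} T.~F.~Bloom, W.~Sawin, C.~Schildkraut, and D.~Zhelezov, The sum-product conjecture is false for real numbers, arXiv:2605.28781.
\bibitem{BG} E.~Bombieri and W.~Gubler, \emph{Heights in Diophantine Geometry}, Cambridge University Press, 2006.
\bibitem{ES} P.~Erd\H os and E.~Szemer\'edi, On sums and products of integers, in: \emph{Studies in Pure Mathematics}, Birkh\"auser, 1983, 213--218.
\bibitem{Gal} P.~X.~Gallagher, A larger sieve, \emph{Acta Arith.} 18 (1971), 77--81.
\bibitem{JS} X.~Jia and J.~Shen, Bounds for the real sum-product exponent, arXiv:2612.49722.
\bibitem{KV} V.~A.~Kaimanovich and A.~M.~Vershik, Random walks on discrete groups: boundary and entropy, \emph{Ann. Probab.} 11 (1983), 457--490.
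\bibitem{OAI} OpenAI, The weak pinned planar distance theorem, preprint, 2026, \url{github.com/openai/math}.
\bibitem{PZ} J.~Pach and D.~Zakharov, Ruzsa's problem on bi-Sidon sets, \emph{Combinatorica} (2025).
\bibitem{RSS} M.~Rudnev, I.~D.~Shkredov, and S.~Stevens, On the energy variant of the sum-product conjecture, \emph{Rev. Mat. Iberoam.} 36 (2020), 207--232.
\bibitem{Sol} J.~Solymosi, Bounding multiplicative energy by the sumset, \emph{Adv. Math.} 222 (2009), 402--408.
\end{thebibliography}

\end{document}
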